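\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{A Nearly Exponential Bound on the Number of Collisions of Hard Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hard balls are the basic mechanical model of a gas, and the number of collisions that $n$ of them can undergo in $\mathbb{R}^d$ has been studied for decades. For identical balls in dimension $d \geq 3$, there are examples with $2^{\lfloor n/2 \rfloor}$ collisions, while the best upper bound has been $n^{Cn}$. This leaves open whether growth of factorial type is possible. In this work, we show that it is not. In every fixed dimension, and for masses and diameters with bounded ratios, $n$ balls collide at most $\exp(Cn\log\log n)$ times. For $d \geq 3$, the exponent is optimal up to the factor $\log\log n$.

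Our approach comes from the analysis of Kaczmarz-type linear solvers under arbitrary sampling. We cut a trajectory into rounds in which every available direction is used, and we measure these rounds by orthogonalization and Gram determinants. The same approach gives an analogue of Meany's inequality for billiards in a cone and, from it, a purely exponential bound for particles on a line.
\end{abstract}

\section{Introduction}

Suppose that $n$ balls move freely in $\mathbb{R}^d$ and collide elastically. The question of how many collisions can occur goes back to Sinai. The number is finite \cite{vaserstein,illner}, and Burago, Ferleger and Kononenko \cite{bfk} bounded it uniformly by
\[
\Big( 32 \sqrt{m_{\max}/m_{\min}}\,(r_{\max}/r_{\min})\, n^{3/2} \Big)^{n^2},
\]
in terms of the extreme masses and radii. For identical balls, Burdzy \cite{burdzy} improved this to $\exp(C(d)\,n\log n)$, which is the best bound known to us. In the other direction, Burago and Ivanov \cite{bi} constructed motions of $n$ identical balls in $\mathbb{R}^3$ with at least $2^{\lfloor n/2\rfloor}$ collisions. The upper bounds share a bottleneck: they eliminate one contact at a time and pay a power of $n$ for each. Thus, they cannot decide whether $n^{cn}$ collisions actually occur.

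In this work, we remove this bottleneck with an idea from numerical linear algebra. Patel, Jahangoshahi and Maldonado \cite{pjm} analyze products of rank-one projections $I - aa^\top$ whose directions may be chosen in an arbitrary, even adaptive, way. They cut the product at the stopping times at which the directions have exhausted the available subspace. They then measure each stretch by orthogonalizing its directions, which leads to the Gram determinant in Meany's inequality \cite{meany}. An elastic collision multiplies the velocity by $I - 2aa^\top$, with $a$ chosen adaptively by the geometry, so the same point of view applies. It lets us charge expensive stretches of a trajectory to mutually orthogonal directions, which are in limited supply. Our contributions are the following.

\begin{enumerate}
\item First, we prove that $n$ balls in $\mathbb{R}^d$ whose masses and diameters lie in $[1,\mu]$ have at most
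\[
\exp\big( C(d,\mu)\, n \log\log n \big)
\]
collisions (Theorem \ref{thm:main}). Hence, the maximal number of collisions is $n^{o(n)}$. This improves the exponent $n\log n$ of \cite{burdzy} for identical balls, and the exponent $n^2\log n$ of \cite{bfk} for unequal ones.
\item Second, we prove that a billiard trajectory in a cone with $M$ linearly independent unit normals has at most $14^M/\sqrt{\det G}$ reflections, where $G$ is their Gram matrix (Theorem \ref{thm:cone}).
\item Finally, we deduce the bound $(14\sqrt{1+\mu})^{n-1}$ when $d=1$ (Corollary \ref{cor:line}).
\end{enumerate}
We do not prove a bound of the form $C^n$ for $d \geq 2$. A factor $\log\log n$ still separates our exponent from that of \cite{bi}.

Several ingredients besides those of \cite{pjm} are borrowed. Induction over stretches that miss a wall is used in \cite{bfk}. Our reduction to a short time interval refines the splitting arguments of \cite{illner,bd}, and the use of a packing bound to reduce the number of contacts to $O(n)$ is due to \cite{burdzy}. We extract a core from a family of sets as in work on sunflowers \cite{alwz}, we use a random subset as in the lower bound for locally decodable codes in \cite{kt}, and we use the dyadic decomposition of Rademacher and Menshov.

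The paper proceeds as follows. In Section \ref{sec:approach}, we describe the model and motivate the proof. In Section \ref{sec:cone}, we treat flat, independent walls. In Section \ref{sec:balls}, we treat hard balls. In Section \ref{sec:conclusion}, we discuss what remains open.

\section{Our Approach} \label{sec:approach}

Here, we write the hard ball system as a sequence of rank-one updates (Section \ref{sub:model}), and we then explain informally why orthogonality limits the number of updates (Section \ref{sub:heuristic}).

\subsection{A Short Description of the Model} \label{sub:model}

Fix $d \geq 1$ and $\mu \geq 1$, and consider at most $n$ balls whose masses $m_p$ and diameters lie in $[1,\mu]$. For a family $z = (z_p)$ of vectors in $\mathbb{R}^d$, let $[z]$ be the concatenation of the vectors $\sqrt{m_p}\,z_p$. If the $z_p$ are the centers, then the configuration is $x = [z]$. All unlabeled norms are Euclidean.

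A \emph{wall} is a pair of balls, $j = \{p,q\}$. If $D_j \in [1,\mu]$ is the sum of their radii, then the \emph{gap} of the wall is
\[
y_j(x) = \big( \norm{z_p - z_q}^2 - D_j^2 \big)/(4\mu).
\]
This convex quadratic has gradient $H_j x$, where $H_j$ is positive semidefinite, $\norm{H_j} \leq 1$, and
\begin{equation} \label{eq:H}
\ip{[e]}{H_j[z]} = \frac{\ip{e_p - e_q}{z_p - z_q}}{2\mu}, \qquad \norm{H_j[z]} \leq \frac{\norm{z_p - z_q}}{\sqrt{2}\,\mu}.
\end{equation}

A \emph{trajectory} is a continuous, piecewise linear curve $x(t)$ on a compact interval, along which all gaps are nonnegative. Its velocity $v(t)$ has constant norm and finitely many jumps. As is customary, multiple collisions are excluded. Thus, at each jump time $s$, one wall $j = j(s)$ collides:
\begin{equation} \label{eq:collision}
y_j(x(s)) = 0, \qquad v(s+) - v(s-) = \lambda_s H_j x(s), \qquad \lambda_s > 0.
\end{equation}
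Because $\norm{v}$ is conserved, \eqref{eq:collision} is the elastic reflection law. We call $\lambda_s$ the \emph{impulse}, and we abbreviate $y_j(x(t))$ to $y_j(t)$. Reversing time, rescaling time, or passing to a uniformly moving frame preserves trajectories. Our bounds do not depend on the time interval, so they also hold for complete motions.

\subsection{A Heuristic Account} \label{sub:heuristic}

Nothing in this subsection is used in the proofs. We will pass repeatedly to a subinterval that keeps a fraction $n^{-O(1)}$ of the collisions. If about $\log n/\log\log n$ walls drop out each time, then the desired bound follows. So, the difficult case is that the same walls are all hit in round after round, while at most moments only a few gaps are appreciably open.

In this case, one of the open walls must receive a total impulse that is much larger than the net change in velocity. Since balls can only push, this impulse carries momentum across a plane, where it is shared by a large group of balls. On the other hand, the net change in velocity keeps the closed gaps closed, so it is nearly orthogonal to their normals. That is, it behaves like a Gram--Schmidt direction. Such directions are orthogonal for nested intervals, and Bessel's inequality allows only a few of them to move large groups of balls.

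Two effects spoil this argument: the set of open walls changes with time, and the walls are curved. We will control the first with a Gram determinant, and the second with one additional linear constraint.

\section{Collision Theory for Independent Walls} \label{sec:cone}

Here, we consider flat walls with independent normals, for which the determinant alone suffices. We use the following identity, on which Meany's inequality also rests.

\begin{lemma}[see \cite{meany,pjm}] \label{lem:meany}
The Gram determinant of $f_1,\ldots,f_k$ equals the Gram determinant of $f_1,\ldots,f_{k-1}$ multiplied by the squared distance from $f_k$ to their span.
\end{lemma}

\subsection{An Analogue of Meany's Inequality}

\begin{theorem} \label{thm:cone}
Let $a_1,\ldots,a_M$ be linearly independent unit vectors with Gram matrix $G$. A billiard trajectory in the cone $\{x : \ip{a_j}{x} \geq 0 \text{ for all } j\}$ that reflects in one wall at a time has at most $14^M/\sqrt{\det G}$ reflections.
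\end{theorem}
\begin{proof}
We use induction on $M$, the case $M=0$ being trivial. Project the trajectory onto the span of the $a_j$. If it has a reflection, then its speed is a positive constant, which we scale to one. Since $\ip{x}{v}$ is continuous at reflections, a shift of time gives $\norm{x(t)}^2 = R^2 + t^2$ with $R \geq 0$. If $R = 0$, then $x = tv$, and a reflection is possible only at $t=0$. If $R>0$, then $\theta = x/\norm{x}$ has speed $R/(R^2+t^2)$, so its path has length at most $\pi$.

Let $\{a_j^*\}$ be the dual basis. Then $h_j = 1/\Vert a_j^* \Vert \leq 1$ is the distance from $a_j$ to the span of the other normals. From $\theta = \sum_j \ip{a_j}{\theta} a_j^*$, we get $\sum_j \ip{a_j}{\theta}/h_j \geq 1$. Since $\sum_{k=1}^M 2^{-k} < 1$, at any time there is a set $K$ of some size $k \geq 1$ such that $\ip{a_j}{\theta} \geq 2^{-k}h_j$ for all $j \in K$. Let $h = \min_{j \in K} h_j$. Start an epoch at this time, and end it when $\theta$ has traveled the distance $2^{-k-1}h$ or the trajectory ends.

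No wall of $K$ is touched during the epoch. By Lemma \ref{lem:meany}, the remaining normals have Gram determinant at least $h^{-2}\det G$. Hence, by induction, the epoch has at most $14^{M-k}h/\sqrt{\det G}$ reflections. Now, cover the trajectory by consecutive epochs. Because $14^{-k}h \leq \frac{2}{7}\,2^{-k-1}h$, the sum of $14^{-k}h$ over all epochs but the last is at most $2\pi/7$. The last epoch adds at most $1/14$, and $2\pi/7 + 1/14 < 1$.
\end{proof}

\subsection{Particles on a Line}

\begin{corollary} \label{cor:line}
If $d=1$, then every trajectory of $n$ balls has at most $(14\sqrt{1+\mu})^{n-1}$ collisions.
\end{corollary}
\begin{proof}
Only neighbors collide. After subtracting the diameters, the motion is a billiard in a cone whose $j^{\text{th}}$ normal has entries proportional to $-m_j^{-1/2}$ and $m_{j+1}^{-1/2}$ in positions $j$ and $j+1$. The earlier normals vanish in position $j+1$. So, the squared distance from $a_j$ to their span is at least $m_j/(m_j + m_{j+1}) \geq 1/(1+\mu)$. Apply Lemma \ref{lem:meany} and Theorem \ref{thm:cone}.
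\end{proof}

Uniform bounds for cones and for the line go back to Sinai \cite{sinai} and Galperin \cite{galperin}, whose bound for the line has the form $n^{O(n)}$ for fixed $\mu$. Neither factor in Theorem \ref{thm:cone} can be dropped. A planar wedge of angle $\alpha$ admits about $\pi/\alpha$ reflections, and there are nearly orthogonal cones with $2^M - 1$ reflections \cite{bi}.

\section{Collision Theory for Hard Balls} \label{sec:balls}

For $d \geq 2$, the normals can be dependent and the walls are curved, so Theorem \ref{thm:cone} does not apply. We first reduce to a short time interval (Section \ref{sub:local}), and we study complete rounds on it (Section \ref{sub:core}). We then define two potentials by orthogonalization (Section \ref{sub:potentials}) and use them to prove the main result (Section \ref{sub:main}).

Throughout this section, $c$ and $C$ are positive constants that depend only on $d$ and $\mu$, and $n$ is sufficiently large in terms of $d$ and $\mu$. We let
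\[
\ell = \log n, \qquad \eps = n^{-30}, \qquad \eta = n^{-10}.
\]

\subsection{Reduction to a Short Interval} \label{sub:local}

The \emph{collision graph} of a time interval joins two balls if they collide in that interval.

\begin{lemma} \label{lem:local}
Suppose a trajectory of at most $n$ balls has $N \geq 1$ collisions. Then some trajectory of at most $n$ balls, with $\norm{v} = 1$ and of duration at most $\eps$, has at least $n^{-36}\ell^{-4n}N$ collisions.
\end{lemma}
\begin{proof}
Consider the pairs $(P,I)$ in which $I$ is a subinterval and $P$ is a union of components of its collision graph. Let $N(P,I)$ count the collisions within $P$ during $I$. Choose a pair that maximizes $N(P,I)\ell^{-4|P|}$, and let $N_1 = N(P,I) \geq \ell^{-4n}N$. Discard the other balls and times, put the center of mass at the origin, and scale to $\norm{v}=1$.

Suppose that, on some $J \subset I$, the largest component omits $k \geq 1$ balls. Then there are at most $k+1$ components, so maximality shows that $J$ has at most
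\begin{equation} \label{eq:split}
(k+1)\ell^{-4k}N_1 \leq (2\ell^{-4})^k N_1
\end{equation}
collisions.

Shift time so that $\norm{x(t)}$ is smallest on $I$ at $t=0$. Let $R = \norm{x(0)} \geq 1/\sqrt{2}$ and $T = n^2R$. By \eqref{eq:collision}, $\ip{x}{v}$ jumps upward at collisions. Hence, $\norm{x}^2 - t^2$ is convex, and $\norm{x - tv}$ is nonincreasing for $t>0$. Therefore,
\[
\norm{x(t)}^2 \geq R^2 + t^2 \quad (t \in I), \qquad \norm{x(t) - tv(t)} \leq R \quad (t>0).
\]
The second inequality bounds the derivative of $x(t)/t$ by $R/t^2$. So, $\norm{x(t)/t - x(T)/T} \leq R/T$ for $t \geq T$. If $p$ and $q$ collide at such a time, then $\norm{z_p(T) - z_q(T)} \leq \mu + 2R \leq CR$. A connected collision graph on $I \cap [T,\infty)$ would give $\norm{x(T)} \leq Cn^{3/2}R < T$, which is impossible. The same holds before $-T$. By \eqref{eq:split}, at least $N_1/2$ collisions occur in $[-T,T]$.

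Suppose that $R > n^3$. Cut $I \cap [-T,T]$ into at most $2n^5$ pieces of length at most $Rn^{-3}$. By \eqref{eq:split}, the pieces whose largest component omits more than $\ell$ balls hold $o(N_1)$ collisions in total. Let $t$ be a time in any other piece. At time $t$, the centers in the largest component of that piece are within $CRn^{-2}$ of one of them, say $z_q$.

Let $J \subset I$ be an interval that contains $t$ and has length at most $\ell^{-2}\norm{x(t)}$. If its collision graph were connected, then every omitted ball would be joined to the component by at most $\ell$ edges, each of length at most $3\ell^{-2}\norm{x(t)}$ at time $t$. This would give
\[
\norm{x(t)}^2 \leq \sum_p m_p \norm{z_p - z_q}^2 \leq C\big( n^{-3} + \ell^{-1} \big)\norm{x(t)}^2,
\]
which is false. Hence, $J$ has at most $2\ell^{-4}N_1$ collisions. Now, $I \cap [-T,T]$ can be cut into $O(\ell^3)$ intervals $J$ with $|J| \leq \ell^{-2}\max\{R, \mathrm{dist}(0,J)\}$. It follows that $[-T,T]$ has only $o(N_1)$ collisions, a contradiction.

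Therefore, $T \leq n^5$, and some subinterval of length at most $\eps$ has at least $n^{-36}N_1$ collisions.
\end{proof}

\subsection{Core Estimates} \label{sub:core}

From here on, we fix a trajectory with $\norm{v}=1$ on an interval $I_0$ of length at most $\eps$. An \emph{interval} is a compact subinterval of $I_0$ whose endpoints are not collision times. Velocities are evaluated only at times that are not collision times.

For $I = [t_0,t_1]$, let $N(I)$ be the number of collisions in $I$, and let $S(I)$ be the set of walls that collide in $I$. Let $\lambda_j(I)$ be the total impulse of wall $j$ in $I$, and define
\[
\Lambda(I) = \sum_j \lambda_j(I), \qquad w(I) = v(t_1) - v(t_0).
\]
A \emph{complete round} of $I$ is an interval $R \subset I$ with $S(R) = S(I)$. Complete rounds play the role of the stretches between stopping times in \cite{pjm}. When we list several rounds, their interiors are disjoint.

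Only the walls in $S(I_0)$ matter, and we number them $1,\ldots,M$. The centers of such a pair remain within $\mu + 2\eps$ of each other on $I_0$. By comparing volumes, each ball belongs to at most $(2\mu+3)^d$ of these walls, so $M \leq Cn$. Fix $t_* \in I_0$, and define
\[
a_j = H_j x(t_*), \qquad \kappa_j(s) = \ip{v(s)}{H_j v(s)} \geq 0.
\]
On $I_0$, we have $\norm{H_jx(t) - a_j} \leq \eps$ and, by \eqref{eq:H}, $\norm{H_jx(t)} \leq 0.8$.

\begin{lemma} \label{lem:core}
Let $I = [t_0,t_1]$ be an interval.
\begin{enumerate}
\item[(a)] Any two velocities on $I$ differ by at most $\Lambda(I)$, and $\Lambda(I) \leq n^2\norm{w(I)}$.
\item[(b)] If wall $j$ collides in $I$ both before and after $t$, then $|\dot y_j(t)| \leq \sigma$ and $y_j(t) \leq \sigma|I|$, where $\sigma = \min\{\Lambda(I), C\max_i \lambda_i(I)\}$.
\item[(c)] For every $s \in I$,
\[
\sum_j \lambda_j(I)\,y_j(s) \geq \frac12\int_{t_0}^s \norm{v(t) - v(t_0)}^2 dt + \frac12\int_s^{t_1} \norm{v(t) - v(t_1)}^2 dt.
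\]
\item[(d)] If an interval $U \subset I$ contains two complete rounds of $I$, then $\Lambda(I) \leq n^7\norm{w(U)}$.
\item[(e)] If $U = [t,t'] \subset I$ and $s,s' \in I$, then $|\kappa_j(s) - \kappa_j(s')| \leq 2\Lambda(I)$ and
\[
\big| \dot y_j(t') - \dot y_j(t) - \ip{a_j}{w(U)} - |U|\kappa_j(s) \big| \leq 3\eps\Lambda(I).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim follows from \eqref{eq:collision}. Choose a root in each component of the collision graph of $I_0$, and let $e_p$ be the position of ball $p$ relative to its root at time $t_*$. Then $\norm{[e]} \leq Cn^{3/2}$, and $\ip{[e]}{a_j} \geq 1/(2\mu)$ by \eqref{eq:H}. So, $\ip{[e]}{H_jx(t)} \geq 1/(4\mu)$ on $I_0$, and $\Lambda(I) \leq 4\mu\ip{[e]}{w(I)} \leq n^2\norm{w(I)}$.

(b) Between collisions, $\ddot y_j = \kappa_j \geq 0$. At a collision with impulse $\lambda_s$, the value $\dot y_j$ changes by at most $\lambda_s$, and it does not change unless the colliding wall shares a ball with $j$. So, its jumps in $I$ have total size at most $\sigma$. Moreover, $\dot y_j \geq 0$ just after a collision of $j$, and $\dot y_j \leq 0$ just before one. Hence, $|\dot y_j| \leq \sigma$ between consecutive collisions of $j$. Integration gives the bound on $y_j$.

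(c) By convexity, $y_j(s) \geq \ip{H_jx(t)}{x(s) - x(t)}$ whenever $j$ collides at time $t$. Thus, the left side is at least $\int_I \ip{x(s) - x(t)}{dv(t)}$. After integration by parts, this integral is
\[
\int_{t_0}^s \big(1 - \ip{v(t)}{v(t_0)}\big)\,dt + \int_s^{t_1}\big(1 - \ip{v(t)}{v(t_1)}\big)\,dt,
\]
which equals the right side because $\norm{v}=1$.

(d) Let $t$ separate the two rounds. By (b), $|\dot y_j(t)| \leq \Lambda(U)$ for all $j \in S(I)$. Let $\Lambda_+ = \Lambda([t,t_1])$ and $w_+ = w([t,t_1])$. For $s \in [t,t_1]$ and $j \in S(I)$, (a) and $\kappa_j(t) \geq 0$ give
\[
\ip{v(t)}{H_jx(s)} = \dot y_j(t) + \int_t^s \ip{v(t)}{H_jv(r)}\,dr \geq -\Lambda(U) - \eps\Lambda_+.
\]
Summing over the collisions in $[t,t_1]$,
\[
\frac{\Lambda_+^2}{2n^4} \leq \frac12\norm{w_+}^2 = -\ip{v(t)}{w_+} \leq \Lambda_+\big(\Lambda(U) + \eps\Lambda_+\big).
\]
So, $\Lambda_+ \leq 4n^4\Lambda(U)$. Time reversal gives the same bound on $[t_0,t]$, and (a) finishes the proof.

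(e) Write $\dot y_j(t') - \dot y_j(t) = \ip{w(U)}{H_jx(t')} + \int_U \ip{v(t)}{H_jv(r)}\,dr$. The first term is within $\eps\Lambda(I)$ of $\ip{a_j}{w(U)}$. By (a), the integrand is within $2\Lambda(I)$ of $\kappa_j(s)$, and so is $\kappa_j(s')$.
\end{proof}

We can now make the first half of the heuristic precise: many complete rounds with few open gaps force a large impulse on a single wall.

\begin{lemma} \label{lem:heavy}
Let $I$ be an interval with $\Lambda = \Lambda(I) > 0$, and let an interval $U \subset I$ contain at least $\ell^6$ complete rounds of $I$. Suppose that each of these rounds, $R$, contains a time at which $y_j \leq \eps\Lambda|R|$ for all but at most $\ell$ walls $j \in S(I)$. Then
\[
\lambda_* := \max_j \lambda_j(U) \geq c\,\ell^2\norm{w(U)}.
\]
\end{lemma}
\begin{proof}
Group the rounds into consecutive triples. Let $U_1,\ldots,U_H$ be the convex hulls of the triples, and let $s_h$ be the given time in the middle round of $U_h$. By Lemma \ref{lem:core}(b),
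\begin{equation} \label{eq:gaps}
y_j(s_h) \leq \min\{\Lambda, C\lambda_*\}\,|U_h| \quad \text{for all } j \in S(I).
\end{equation}
By Lemma \ref{lem:core}(d), $\Lambda \leq n^7M\lambda_*$, so that $\eps\Lambda^2 \leq \lambda_*^2$. Using \eqref{eq:gaps} for the exceptional walls and the hypothesis for the others,
\begin{equation} \label{eq:F}
\sum_j \lambda_j(U)\,y_j(s_h) \leq (C\ell\lambda_*^2 + \eps\Lambda^2)|U_h| \leq C\ell\lambda_*^2|U_h|.
\end{equation}

Next, we compare lengths. Let $g < h < H$, and let $t$ be either endpoint of $U_{h+1}$. Lemma \ref{lem:core}(c) on $[s_g,t]$ with $s = s_g$, together with \eqref{eq:gaps}, gives $\int_{U_h}\norm{v - v(t)}^2 \leq 2\Lambda^2|U_g|$. Using both endpoints,
\[
|U_h|\norm{w(U_{h+1})}^2 \leq 8\Lambda^2|U_g|.
\]
By Lemma \ref{lem:core}(d), it follows that $|U_h| \leq 8n^{14}|U_g|$. By time reversal, the same holds for $1 < h < g$.

Thus, the lengths of $U_2,\ldots,U_{H-1}$ fall into $O(\ell)$ dyadic classes, and some class $[\rho,2\rho)$ contains at least $c\ell^5$ of them. Let $g$ and $h$ be its first and last indices, so that $s_h - s_g \geq c\ell^5\rho$. Add Lemma \ref{lem:core}(c) on $U = [t_0,t_1]$ at $s_g$ and at $s_h$. By \eqref{eq:F},
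\[
C\ell\lambda_*^2\rho \geq \frac12\int_{s_g}^{s_h}\big(\norm{v - v(t_1)}^2 + \norm{v - v(t_0)}^2\big) \geq \frac14\norm{w(U)}^2(s_h - s_g) \geq c\ell^5\rho\norm{w(U)}^2. \qedhere
\]
\end{proof}

\subsection{Two Potentials from Orthogonalization} \label{sub:potentials}

To make the normals independent, we give each one a private coordinate. With $\delta_j$ the $j^{\text{th}}$ standard basis vector of $\mathbb{R}^M$, let
\[
b_j = (a_j, \eta\,\delta_j).
\]
Then $\norm{b_j} \leq 1$, and $b_j$ has distance at least $\eta$ from the span of the others. For a set of walls $S$, let $L(S)$ and $G_S$ be the span and the Gram matrix of $\{b_j : j \in S\}$. The basis of $L(S)$ dual to these vectors has norms at most $1/\eta$. For $T \subset S$, the dual vectors indexed by $T$ span
\[
E_S(T) = L(S) \ominus L(S \setminus T),
\]
where $\ominus$ denotes the relative orthogonal complement. For subspaces $E$ and $E'$, let $\cos(E,E') = \norm{P_EP_{E'}}$, where $P_E$ is the orthogonal projection onto $E$.

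Our first potential is a ratio of Gram determinants. Let $D$ be a random set that contains each wall independently with probability $\ell^{-2}$, and define
\[
\theta_D(S) = \log\frac{\det G_{S\setminus D}}{\det G_S}, \qquad \Theta(S) = \mathbb{E}[\theta_D(S)].
\]

\begin{lemma} \label{lem:theta}
For every $D$, $\theta_D(S)$ is nondecreasing in $S$. Moreover, $0 \leq \Theta(S) \leq Cn/\ell$. If $T \subset S \setminus D$ and $T' \subset S \cap D$, then
\[
\theta_D(S) - \theta_D(S\setminus T) \geq \cos^2\big(E_S(T), E_S(T')\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:meany}, $\theta_D(S) = -2\sum_{j \in S \cap D}\log h_j$, where $h_j \in [\eta,1]$ is the distance from $b_j$ to the span of those $b_i$, $i \in S$, for which $i \notin D$ or $i<j$. Enlarging $S$ decreases these distances and adds nonnegative terms. Also, $\Theta(S) \leq 20\ell \cdot M\ell^{-2}$.

For $A \subset S$, let $V(A)$ be the Gram determinant of the dual vectors indexed by $A$. The dual basis has Gram matrix $G_S^{-1}$, so Jacobi's identity for complementary minors gives $V(A) = \det G_{S\setminus A}/\det G_S$. With $A = S \cap D$,
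\[
\theta_D(S) - \theta_D(S \setminus T) = -\log\frac{V(A \cup T)}{V(A)V(T)} = -\log\det(I - \Gamma^\top\Gamma),
\]
where $\Gamma$ holds the inner products between orthonormal bases of $E_S(A)$ and $E_S(T)$. The last expression is at least $\norm{\Gamma}^2$, and $E_S(T') \subset E_S(A)$.
\end{proof}

Our second potential measures the collective motion of large groups of balls. For each of the $d$ coordinate directions, list the balls in decreasing order of that coordinate at time $t_*$. For each dyadic segment $\{r2^h+1,\ldots,(r+1)2^h\}$ contained in this list, form the \emph{test vector} $f = ([e],0)$, where $e_p$ is the unit vector of that direction for the balls in the segment and is zero otherwise. Let $Q = \sum_f ff^\top$, summed over all test vectors, and let $\norm{u}_Q^2 = \ip{u}{Qu}$. Then
\begin{equation} \label{eq:trace}
\tr Q \leq \mu dn(1 + \log_2 n), \qquad \norm{u}_Q \leq n\norm{u}.
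\end{equation}
For $\kappa \in \mathbb{R}^M$, define
\[
L_\kappa(S) = \Big\{ \sum_{j \in S}\xi_jb_j : \sum_{j \in S}\xi_j\kappa_j = 0 \Big\}, \qquad \Psi_\kappa(S) = \tr\big(QP_{L(S)}\big) + \tr\big(QP_{L_\kappa(S)}\big).
\]

\begin{lemma} \label{lem:psi}
The following statements hold.
\begin{enumerate}
\item[(a)] $\Psi_\kappa(S)$ is nondecreasing in $S$, and $0 \leq \Psi_\kappa(S) \leq Cn\ell$.
\item[(b)] If $S' \subset S$ and $u$ is a unit vector in $L(S) \ominus L(S')$ or in $L_\kappa(S) \ominus L_\kappa(S')$, then $\Psi_\kappa(S) - \Psi_\kappa(S') \geq \norm{u}_Q^2$.
\item[(c)] If $\xi_j \geq 0$ for all $j$, then $\Vert \sum_j \xi_jb_j \Vert_Q \geq c\,\ell^{-1/2}\max_j\xi_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both families of subspaces increase with $S$, and $Q$ is positive semidefinite. With \eqref{eq:trace}, this gives (a) and (b).

For (c), fix a wall $j$. At time $t_*$, its two centers differ by at least $1/\sqrt{d}$ in some coordinate. Take an initial segment of the corresponding list that contains exactly one of the two balls. Let $e_p$ be the unit vector of that direction on this segment and zero elsewhere. By \eqref{eq:H}, $\ip{[e]}{a_i} \geq 0$ for every wall $i$, and $\ip{[e]}{a_j} \geq 1/(2\mu\sqrt{d})$. So, $\ip{([e],0)}{\sum_i\xi_ib_i} \geq c\,\xi_j$. Since $([e],0)$ is a sum of at most $1 + \log_2 n$ distinct test vectors, the Cauchy--Schwarz inequality gives (c).
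\end{proof}

\subsection{Main Result for Hard Balls} \label{sub:main}

The next result says that, at a polynomial cost in collisions, we can always remove many walls or decrease one of the potentials.

\begin{proposition} \label{prop:descent}
Let $k = \ell/(10\log\ell)$. If $N(I) \geq n^{40}$, then there is an interval $J \subset I$ with $N(J) \geq n^{-40}N(I)$ for which one of the following holds:
\begin{enumerate}
\item[(A)] $|S(I)| - |S(J)| > k$;
\item[(B)] $\Theta(S(I)) - \Theta(S(J)) \geq c$;
\item[(C)] $\Psi_{\kappa(s)}(S(I)) - \Psi_{\kappa(s)}(S(J)) \geq \ell^2$ for every $s \in J$ that is not a collision time.
\end{enumerate}
\end{proposition}
\begin{proof}
We first produce many candidates for $J$. We then select a family of candidates whose missing walls are well spread, and we distinguish two cases according to the angles between the associated subspaces.

\medskip\noindent\underline{Step 1: Candidates.} Cut $I$ into $n^{35}$ consecutive intervals $B_i$, called blocks, each with at least $\lfloor n^{-35}N(I)\rfloor$ collisions. In each block, set aside the first and the last collision of every wall. The other collisions form at most $2M+1$ runs. Let $J_i \subset B_i$ be an interval whose collisions are exactly those of the longest run, so that $N(J_i) \geq n^{-40}N(I)$. Let $t_i$ be the left endpoint of $J_i$. Every wall of $S(J_i)$ collides in $B_i$ before and after $J_i$. By Lemma \ref{lem:core}(b),
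\begin{equation} \label{eq:closed}
|\dot y_j(t_i)| \leq \Lambda(B_i) \quad\text{and}\quad y_j(t_i) \leq \Lambda(B_i)|B_i| \quad\text{for all } j \in S(J_i).
\end{equation}
Let $K_i = S(I)\setminus S(J_i)$. If some $|K_i| > k$, then (A) holds. So, assume that $|K_i| \leq k$ for all $i$.

\medskip\noindent\underline{Step 2: A spread family.} For $Z \subset S(I)$ and a union $I'$ of consecutive blocks, let $X(Z,I') = \{i : B_i \subset I',\ Z \subset K_i\}$. Choose $Z$ and $I'$ to maximize
\[
|X(Z,I')|\;\ell^{\,3|Z| + 7|S(I)\setminus S(I')|},
\]
and write $X_0 = X(Z,I')$, $S = S(I')$ and $\Lambda = \Lambda(I')$. The maximum is at least $n^{35}$. Both $Z$ and $S(I)\setminus S$ lie in $K_i$ for $i \in X_0$, so $|X_0| \geq n^{35}\ell^{-10k} = n^{34}$. By maximality,
\begin{equation} \label{eq:spread}
|\{i \in X_0 : A \subset K_i\}| \leq \ell^{-3|A|}|X_0| \quad\text{for every } A \subset S(I)\setminus Z.
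\end{equation}
Also by maximality, any union of consecutive blocks in $I'$ that has more than $\ell^{-7}|X_0|$ indices from $X_0$ is a complete round of $I'$.

By \eqref{eq:spread}, $S(I)\setminus S \subset Z$. Hence, $S_0 = S(I)\setminus Z$ is contained in $S$. For $i \in X_0$, define
\[
T_i = K_i\setminus Z, \qquad E_i = E_{S_0}(T_i), \qquad F = L(S)\ominus L(S_0).
\]
Then $S(J_i) = S_0\setminus T_i$, and $L(S)\ominus L(S(J_i)) = F\oplus E_i$. Finally, let $X = \{i \in X_0 : \Lambda(B_i) \leq \eps\Lambda\}$. At most $n^{30}$ indices are lost, so $|X| \geq |X_0|/2$. We call an ordered pair $(i,i') \in X^2$ \emph{aligned} if $\cos(E_i,E_{i'}) > 1/32$, and we let $\phi = 10^{-4}$.

\medskip\noindent\underline{Case 1: At least $\phi|X|^2$ pairs are aligned.} Then some $i$ is aligned with all members of a set $X_1 \subset X$ with $|X_1| \geq \phi|X_0|/2$. The random variable
\[
\zeta = \frac{1}{|X_1|}\sum_{i' \in X_1}\ell^{2|T_{i'}|}\,\mathbf{1}[T_{i'} \subset D]
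\]
has mean one. By \eqref{eq:spread},
\[
\mathbb{E}[\zeta^2] = \frac{1}{|X_1|^2}\sum_{i',i'' \in X_1}\ell^{2|T_{i'}\cap T_{i''}|} \leq \frac{2}{\phi}\max_{i'}\sum_{A \subset T_{i'}}\ell^{2|A|}\ell^{-3|A|} \leq \frac{2}{\phi}\Big(1 + \frac1\ell\Big)^k \leq \frac{6}{\phi}.
\]
So, with probability at least $\phi/6$, $D$ contains $T_{i'}$ for some $i' \in X_1$. The probability that $D$ meets $T_i$ is at most $k\ell^{-2}$. Thus, with probability at least $\phi/10$, Lemma \ref{lem:theta} gives $\theta_D(S_0) - \theta_D(S_0\setminus T_i) \geq 2^{-10}$. By the monotonicity of $\theta_D$, (B) holds for $J = J_i$.

\medskip\noindent\underline{Case 2: Fewer than $\phi|X|^2$ pairs are aligned.} We will prove (C). For $s \in I'$, let $g(s) \in L(S)$ be defined by $\ip{b_j}{g(s)} = \kappa_j(s)$ for all $j \in S$. Then
\begin{equation} \label{eq:Lkappa}
L_{\kappa(s)}(S') = L(S')\cap g(s)^\perp \quad\text{for every } S' \subset S.
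\end{equation}
Fix a reference time $s_0 \in I'$, and let $\bar g = P_{L(S_0)}g(s_0)$.

\emph{Choosing two candidates.} Let $Y = \{i \in X : \norm{P_{E_i}\bar g} > \norm{\bar g}/4\}$. If $Y$ is nonempty, then the average over $Y$ of the unit vectors $P_{E_i}\bar g/\norm{P_{E_i}\bar g}$ has norm greater than $1/4$. Expanding its square gives $1/16 < 1/32 + \phi|X|^2/|Y|^2$. So, $|Y| < 0.06|X|$. Also, at most a quarter of the pairs in $X^2$ have fewer than $|X|/10$ members of $X$ strictly between them. Therefore, we can choose $i < i'$ in $X\setminus Y$ that are not aligned and that have at least $|X|/10$ members of $X$ between them.

Let $U = [t_i,t_{i'}]$ and $\omega = \norm{w(U)}$. Group the blocks between $B_i$ and $B_{i'}$ into runs that each have $\lfloor\ell^{-7}|X_0|\rfloor + 1$ indices from $X$. This produces at least $\ell^6$ complete rounds of $I'$ inside $U$. By \eqref{eq:closed}, they satisfy the hypothesis of Lemma \ref{lem:heavy}. By Lemma \ref{lem:core}(a,d), $\Lambda(U) \leq n^2\omega$ and $\Lambda \leq n^7\omega$.

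\emph{Decomposing the change in velocity.} Define
\[
W = \frac1\omega\sum_j\lambda_j(U)b_j, \qquad \gamma(s) = \frac{|U|}{\omega}g(s), \qquad \gamma = \gamma(s_0), \qquad \bar\gamma = \frac{|U|}{\omega}\bar g.
\]
The vector $\sum_j\lambda_j(U)a_j$ is within $\eps\Lambda(U)$ of $w(U)$. Using this, Lemmas \ref{lem:heavy} and \ref{lem:psi}(c), and $\kappa_j \geq 0$, respectively,
\begin{equation} \label{eq:W}
\norm{W} \leq 1 + 2n^{-8}, \qquad \norm{W}_Q \geq c\,\ell^{3/2} \geq 300\ell, \qquad \ip{\gamma}{W} \geq 0.
\end{equation}
For $j \in S(J_i)\cap S(J_{i'})$, \eqref{eq:closed} and Lemma \ref{lem:core}(e) give $|\ip{a_j}{w(U)} + |U|\kappa_j(s_0)| \leq 5\eps\Lambda$. Hence,
\[
|\ip{b_j}{W + \gamma}| \leq \big(6\eps\Lambda + \eta^2\Lambda(U)\big)/\omega \leq 2n^{-18}.
\]
Expand $W+\gamma$ in the dual basis of $L(S)$. The dual vectors with indices outside $S(J_i)\cap S(J_{i'})$ span $F + E_i + E_{i'}$. So, $W + \gamma$ is within $2Mn^{-18}/\eta \leq n^{-6}$ of this subspace. Since $\gamma - \bar\gamma \in F$, we can write
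\begin{equation} \label{eq:decomp}
W = f + f_i + f_{i'} - \bar\gamma + r,
\end{equation}
where $f \in F$, $f_i \in E_i$, $f_{i'} \in E_{i'}$, $r \perp F$ and $\norm{r} \leq n^{-6}$. In the same way, the first part of Lemma \ref{lem:core}(e) gives
\begin{equation} \label{eq:stable}
\norm{\gamma(s) - \gamma} \leq 2M\eps\Lambda/(\eta\omega) \leq n^{-6} \quad\text{for all } s \in I'.
\end{equation}

The vectors $f_i$, $f_{i'}$ and $\bar\gamma$ are orthogonal to $f$. By the choice of $i$ and $i'$, the cosines between them are at most $1/4$ in absolute value. Therefore,
\[
\norm{f}^2 + \tfrac12\big(\norm{f_i}^2 + \norm{f_{i'}}^2 + \norm{\bar\gamma}^2\big) \leq \norm{W - r}^2 \leq 2,
\]
and each of these four vectors has norm at most $2$.

\emph{Locating the large direction.} If $F\oplus E_i$ or $F\oplus E_{i'}$ contains a unit vector $u$ with $\norm{u}_Q \geq \ell$, then Lemma \ref{lem:psi}(a,b) gives (C) for $J_i$ or for $J_{i'}$. So, assume that
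\begin{equation} \label{eq:light}
\norm{u}_Q \leq \ell\norm{u} \quad\text{on } F\oplus E_i \text{ and on } F\oplus E_{i'}.
\end{equation}
Then \eqref{eq:trace}, \eqref{eq:W} and \eqref{eq:decomp} imply $\norm{\bar\gamma}_Q \geq 290\ell$, and so $\norm{\bar\gamma} \geq 1/n$. Taking the inner product of \eqref{eq:decomp} with $\gamma$ and using $\ip{\gamma}{W} \geq 0$,
\[
\norm{\bar\gamma}^2 \leq \ip{\gamma}{f + f_i} + \ip{\gamma}{f_{i'}} + \ip{\bar\gamma}{r} \leq 4\norm{P_{F\oplus E_i}\gamma} + 2\Vert P_{F\oplus E_{i'}}\gamma \Vert + \tfrac12\norm{\bar\gamma}^2.
\]
Hence, one of the two projections has norm at least $\norm{\bar\gamma}^2/12$. The order of $i$ and $i'$ no longer matters, so we may suppose that it is the first. Let $\Pi = P_{F\oplus E_i}$.

Now, fix $s \in J_i$, and let $\alpha = \Pi\gamma(s)$ and $\beta = \gamma(s) - \alpha \in L(S(J_i))$. Because $\gamma - \Pi\gamma = \bar\gamma - \Pi\bar\gamma$, \eqref{eq:stable} and \eqref{eq:light} give
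\[
\norm{\alpha} \geq \norm{\bar\gamma}^2/24, \qquad \norm{\beta} \leq 2\norm{\bar\gamma} \leq 4, \qquad \norm{\beta}_Q \geq 280\ell.
\]
Consider
\[
u = \beta - \frac{\norm{\beta}^2}{\norm{\alpha}^2}\,\alpha.
\]
The second term lies in $F\oplus E_i$ and has norm at most $96$. So, $\norm{u} \leq 100$ and, by \eqref{eq:light}, $\norm{u}_Q \geq 184\ell$. Moreover, $\ip{u}{\gamma(s)} = 0$, and $\ip{u}{u'} = \ip{\gamma(s)}{u'}$ for every $u' \in L(S(J_i))$. By \eqref{eq:Lkappa}, this means that
\[
u \in L_{\kappa(s)}(S)\ominus L_{\kappa(s)}(S(J_i)).
\]
Lemma \ref{lem:psi}(a,b) now gives (C) for $J = J_i$.
\end{proof}

It remains to iterate Proposition \ref{prop:descent}.

\begin{theorem} \label{thm:main}
For every $d \geq 1$ and $\mu \geq 1$, there is a constant $C = C(d,\mu)$ with the following property. For all $n \geq 3$, every trajectory of at most $n$ balls in $\mathbb{R}^d$, with masses and diameters in $[1,\mu]$, has at most $\exp(Cn\log\log n)$ collisions.
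\end{theorem}
\begin{proof}
Since $n$ is only an upper bound on the number of balls, it suffices to treat large $n$. By Lemma \ref{lem:local}, it also suffices to bound $N(I_0)$ in the setting of Section \ref{sub:core}.

Apply Proposition \ref{prop:descent} repeatedly for as long as the current interval has at least $n^{40}$ collisions. Each application removes at least one wall, so we obtain a finite chain $I_0 \supset I_1 \supset \cdots \supset I_h$ with $N(I_0) \leq n^{40(h+1)}$. Fix a time $s \in I_h$ that is not a collision time, and let $\kappa = \kappa(s)$. The quantities $|S|$, $\Theta$ and $\Psi_\kappa$ are nonnegative and do not increase along the chain. Because $s$ belongs to every interval of the chain, each step of type (C) decreases this one function $\Psi_\kappa$ by at least $\ell^2$.

Hence, there are at most $M/k$ steps of type (A). By Lemmas \ref{lem:theta} and \ref{lem:psi}, there are at most $Cn/\ell$ steps of each of the types (B) and (C). Therefore,
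\[
\log N(I_0) \leq 40\ell\Big(\frac{10M\log\ell}{\ell} + \frac{Cn}{\ell} + 1\Big) \leq Cn\log\log n. \qedhere
\]
\end{proof}

For $d \geq 3$ and $n \geq 3$, let $\mathcal{K}(n,d)$ be the maximal number of collisions of $n$ identical balls in $\mathbb{R}^d$. Theorem \ref{thm:main} and the examples of \cite{bi} now give
\[
\lfloor n/2\rfloor\log 2 \;\leq\; \log\mathcal{K}(n,d) \;\leq\; C(d)\,n\log\log n.
\]

\section{Conclusion} \label{sec:conclusion}

Our aim was to decide whether $n$ hard balls in a fixed dimension can collide $n^{cn}$ times, and we have shown that they cannot. We treated collisions as adaptively chosen rank-one updates, cut the trajectory into complete rounds, and measured the rounds by orthogonalizing the wall normals. For flat, independent walls, the Gram determinant controlled the count directly. For hard balls, a regularized determinant and a bound on collective motion showed that all but $O(n/\log n)$ steps of the recursion remove many walls at once.

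The main question left open is whether the true growth is $C^n$. Our factor $\log\log n$ comes from several polylogarithmic losses, including the dyadic decomposition in Lemma \ref{lem:psi} and the regularization in Lemma \ref{lem:theta}, and we do not know how to remove them. We have also made no attempt to optimize the dependence on $d$ and $\mu$.

\end{document}
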